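\documentclass[12pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{indentfirst}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}

\title{Density of stationary geodesic nets of prescribed combinatorial type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a Baire-generic metric on a closed manifold of dimension $n\ge3$, we show that all but finitely many $2$-connected graphs of minimum degree at least three are each realized by a family of embedded stationary geodesic nets with dense union. These nets contain no closed geodesic, and two vertices and $2n+1$ edges suffice. For an arbitrary metric and $n\ge2$, the stationary geodesic nets that have at most $(5n)^5$ edges and contain no closed geodesic have dense union.
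\end{abstract}

\section{Introduction}

Closed geodesics exist on every closed Riemannian manifold~\cite{LF}, but little is known about where they lie. On a surface with a $C^\infty$-generic metric their union is dense, by a theorem of Irie~\cite{Irie}, and a recent preprint of Liu and Ures~\cite{LiuUres} obtains density in the unit tangent bundle. We know of no such theorem for $C^\infty$-generic metrics in higher dimensions.

More can be said when the circle is replaced by a graph. A \textit{stationary geodesic net} consists of finitely many geodesic segments with positive integer multiplicities, joined so that the weighted unit tangent vectors cancel at each vertex. Using min-max theory, Liokumovich and Staffa~\cite{LS} proved that such nets have dense union for generic metrics. Generic equidistribution is due to Li and Staffa~\cite{LiStaffa} in dimensions two and three, and to Staffa~\cite{Staffa} in general. The nets in these theorems could be unions of closed geodesics. Talipov~\cite{Talipov} showed that for generic metrics in dimension $n\ge3$, density still holds for the \textit{essential} embedded nets, those which are not such unions.

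None of these results controls the graph. Talipov builds an eyeglass or a figure-eight when the nets meeting a given open set are closed geodesics. Otherwise he uses a net that is already there, whose shape is unknown. Nets of a specified shape have been found for special metrics. Examples are the $\theta$-graphs of Hass--Morgan~\cite{HM} and Sciaraffia~\cite{Sciaraffia} on nearly round spheres, and the stable nets of Cheng~\cite{Cheng} on certain convex hypersurfaces.

We show that the graph can be chosen in advance, almost arbitrarily. By a \textit{block} we mean a finite connected multigraph without loops or cut vertices in which every vertex has degree at least three. A \textit{chord} of a cycle $C$ is a path that meets $C$ exactly in its two distinct endpoints. Chords are \textit{disjoint} if their interiors are disjoint.

\medskip
\textbf{Main Theorem.} Let $M^n$ be a closed connected manifold.
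\begin{itemize}
\item[(a)] If $n\ge3$, a $C^\infty$-generic metric on $M$ has the following property. Let $\Gamma$ be any block containing a cycle with $2n-1$ disjoint chords, and let $U\subset M$ be any nonempty open set. Then there is an embedded stationary geodesic net modelled on $\Gamma$ that contains no closed geodesic and has all its vertices in $U$. For each $n$, all but finitely many blocks contain such a cycle.
\item[(b)] If $n\ge2$, then for every smooth metric on $M$, every nonempty open set contains a vertex of a stationary geodesic net that has at most $(5n)^5$ edges and contains no closed geodesic.
\end{itemize}

Part (a) applies to the graph with two vertices joined by $2n+1$ edges, and to every Hamiltonian trivalent graph with at least $4n-2$ vertices. In dimension three it also applies to the complete graph $K_5$. In part (b) the edges may cross, and the net becomes embedded once the crossings are declared to be vertices~\cite[Lemma~2.5]{LS}. So each part implies the theorem of~\cite{Talipov}. Part (b) also answers Problem~2.0.1 of Nabutovsky--Parsch~\cite{NP} for every metric, with a number of edges that depends only on the dimension.

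We do not bound the lengths or the multiplicities. We also leave open the finitely many exceptional blocks, among them the $\theta$-graph.

\medskip
\textbf{Outline.}
No min-max theory is used. In Section~\ref{sec-2} we deduce from Poincar\'e recurrence that, for a generic pair of points, the force which one geodesic exerts on them is almost exactly reversed by another geodesic. Recurrence plays a similar role in control theory, where it reverses a drift~\cite{Lobry}.

Section~\ref{sec-3} proves part (a). A short segment and its reversal form an almost closed geodesic. Its failure to close is measured by $2n-1$ numbers, and we cancel these exactly with the weights of $2n-1$ light chords. The rest of the graph is then attached one path at a time, using conformal perturbations as in~\cite{Talipov}.

Section~\ref{sec-4} proves part (b). There the metric cannot be changed, and the difficulty is to make the weights rational. We build a configuration of bounded size, with weights of both signs, which is nondegenerate modulo isometries. Recurrence then makes the weights positive.

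\section{Geodesic nets}\label{sec-2}

Let $(M^n,g)$ be closed, connected and smooth, with $n\ge2$. Geodesics have unit speed, and $\phi_t$ is the geodesic flow on the unit tangent bundle $SM$. Fix $r>0$ below the injectivity radius such that, for $0<d(p,a)<r$, the Hessian of $d(\cdot,a)$ at $p$ is positive definite on the orthogonal complement of its gradient. We take $r$ to work for all metrics near $g$. Segments of length less than $r$ are called \textit{short}.

\begin{definition}
A \textit{real net} modelled on a finite multigraph $\Gamma$ is a continuous map $\Gamma\to M$ taking each edge $e$ to a nonconstant geodesic segment, together with weights $w_e>0$. It is \textit{embedded} if the map is injective. The \textit{direction} of an end of an edge is the unit vector at the vertex that points into the edge. The net is \textit{stationary} if the weighted sum of the directions vanishes at each vertex. A \textit{stationary geodesic net} is a stationary real net with integer weights.
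\end{definition}

Two geodesic segments that have no common tangent line meet in finitely many points. Likewise, a segment has finitely many self-intersections unless it runs more than once around a closed geodesic.

Call a segment $\gamma:[0,\ell]\to M$ from $x$ to $y$ \textit{nonconjugate} if $x$ and $y$ are not conjugate along it. Such a segment varies smoothly with its endpoints. Its length defines a smooth function $L_\gamma$ near $(x,y)$, with
\[
\nabla L_\gamma(x,y)=\bigl(-\dot\gamma(0),\dot\gamma(\ell)\bigr)\in T_xM\times T_yM .
\]
Let $D(x,y)$ be the set of these vectors, over all nonconjugate segments from $x$ to $y$.

\begin{definition}
A pair $(x,y)$ is \textit{recurrent} if $-D(x,y)\subset\overline{D(x,y)}$.
\end{definition}

\begin{proposition}\label{recurrence}
For every metric, the recurrent pairs form a residual subset of $M\times M$.
\end{proposition}

\begin{proof}
Let $\mathcal R\subset SM\times SM$ consist of the initial and final velocities of nonconjugate segments. Conjugate times are isolated, so $\overline{\mathcal R}$ contains $(v,\phi_tv)$ for all $v$ and all $t>0$. By Poincar\'e recurrence, for a dense set of $v$ there are $T_i\to\infty$ with $\phi_{T_i}(-v)\to-v$. Then $\phi_{T_i-t}(-v)\to-\phi_tv$, so $(-v,-\phi_tv)\in\overline{\mathcal R}$. By continuity this holds for all $v$. Hence $-\mathcal R\subset\overline{\mathcal R}$.

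Let $\pi:SM\times SM\to M\times M$ be the projection, and let $O$ range over a countable basis of $SM\times SM$. Each set $\pi(\mathcal R\cap O)$ is open, so its boundary is nowhere dense. Suppose that $(x,y)$ lies on none of these boundaries. If $O$ contains a point of $\overline{\mathcal R}$ above $(x,y)$, then $(x,y)$ lies in the closure of $\pi(\mathcal R\cap O)$, and therefore in the set itself. Thus the fiber of $\mathcal R$ above $(x,y)$ is dense in the fiber of $\overline{\mathcal R}$, and $(x,y)$ is recurrent.
\end{proof}

\section{Proof of Main Theorem: generic metrics}\label{sec-3}

In this section $n\ge3$.

\begin{proposition}\label{prop-a}
Let $\Gamma$ be a block containing a cycle with $2n-1$ disjoint chords, and let $U\subset M$ be nonempty and open. Let $\mathcal M_{\Gamma,U}$ be the set of metrics admitting an embedded stationary geodesic net modelled on $\Gamma$, with all vertices in $U$ and with no two opposite directions at any vertex. Then $\mathcal M_{\Gamma,U}$ contains a $C^\infty$-open dense set.
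\end{proposition}

We first collect the perturbations that we need. A \textit{geodesic graph} is the image of an embedded real net, not necessarily stationary. An \textit{ear} of a geodesic graph $N$ is an embedded geodesic segment meeting $N$ exactly in its two distinct endpoints. A \textit{perturbation off} a compact set $N$ replaces $g$ by $e^{2f}g$, where $f$ is supported in $M\setminus N$ and is as $C^\infty$-small as we wish. The new metric is again called $g$. An interior point of a segment is \textit{free} if it lies outside $N$ and the segment visits it only once.

The first lemma is the conformal construction used in~\cite{Talipov}.

\begin{lemma}\label{bend}
Cut a geodesic segment $\sigma$ at finitely many free points, and replace each piece by a sufficiently close geodesic. After a perturbation off $N$, supported in small balls about the cut points, there is a geodesic $C^\infty$-close to $\sigma$ that agrees with the new pieces outside these balls.
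\end{lemma}

\begin{proof}
Choose disjoint balls that miss $N$ and each meet $\sigma$ in one short arc. Extend the new pieces slightly, and interpolate between consecutive ones with a fixed cutoff in local coordinates. The curvature vector $\kappa$ of the resulting curve $\tilde\sigma$ is supported well inside the balls. It tends to zero in $C^\infty$ as the new pieces approach the old ones. For $h\perp\dot{\tilde\sigma}(s)$ put
\[
f\bigl(\exp_{\tilde\sigma(s)}h\bigr)=\chi(|h|)\,\langle\kappa(s),h\rangle ,
\]
where $\chi$ is a fixed cutoff with small support, equal to $1$ near $0$. Along $\tilde\sigma$ we have $(\nabla f)^\perp=\kappa$. This says that $\tilde\sigma$, suitably parametrized, is a geodesic of $e^{2f}g$.
\end{proof}

In particular, the directions of all the ends of edges in a geodesic graph can be changed independently by small amounts. The vertices and the metric near them stay the same, and the graph stays embedded. We call this \textit{tilting}.

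\begin{lemma}\label{clear}
Let $\sigma$ be a geodesic joining distinct points of a geodesic graph $N$, and suppose that neither of its end directions points along $N$. After a perturbation off $N$, there is an ear with the same endpoints and end directions as $\sigma$.
\end{lemma}

\begin{proof}
The unit vectors whose geodesics meet a given segment form a smooth image of a manifold of dimension $n+1<2n-1$. So any geodesic segment can be approximated by one that misses finitely many given segments.

If $\sigma$ runs more than once around a closed geodesic, shorten it by whole periods. Now all interior points sufficiently near its ends are free. Cut it at one such point near each end, and replace the middle piece by a geodesic missing $N$. Lemma~\ref{bend} gives a geodesic that meets $N$ only at its ends.

This geodesic has finitely many self-intersections. Cut it at free points into very short pieces, and keep the first and the last. Move the others one at a time so that nonconsecutive pieces become disjoint, and apply Lemma~\ref{bend} again.
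\end{proof}

\begin{lemma}\label{ear}
Let $N$ be a geodesic graph containing no closed geodesic, and let $x\ne y$ be points of $N$. After a perturbation off $N$, there is an ear from $x$ to $y$.
\end{lemma}

\begin{proof}
We use a theorem of Nabutovsky and Rotman~\cite{NR}: for every $j\ge1$, any two points of a closed Riemannian $n$-manifold are joined by at least $j$ distinct geodesics of length at most $4nj^2\operatorname{diam}M$.

Let $u$ range over the finitely many unit vectors at $x$ or $y$ that point along $N$, and let $\gamma_u$ be the corresponding rays. Since $N$ contains no closed geodesic, there is a largest $t_u<\infty$ with $\gamma_u([0,t_u])\subset N$. So the number $q$ of geodesics from $x$ to $y$ inside $N$ is finite. Perturbations off $N$ change neither $t_u$ nor $q$. Fix $L>4n(q+1)^2\operatorname{diam}M$. Call $(u,t)$ a \textit{hit} if $t_u<t\le L$ and $\{\gamma_u(0),\gamma_u(t)\}=\{x,y\}$.

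A geodesic cannot revisit a point within time $r$. Hence there are finitely many hits. For the same reason, after a small enough perturbation off $N$ each new hit is close to an old one, and at most one is close to each old one.

Suppose there is a hit $(u,T)$, and take $T$ minimal for this $u$. By minimality, $\gamma_u|_{[t_u,T]}$ does not run more than once around a closed geodesic. So it has a free point just after time $t_u$. This point is still free on $\gamma_u|_{[t_u,T+\delta]}$ for small $\delta>0$. Cut there, and use Lemma~\ref{bend} to replace the second piece by a geodesic missing $x$ and $y$. This destroys the hit, so the number of hits drops. After finitely many steps there are none.

By the theorem quoted above, some geodesic from $x$ to $y$ of length at most $L$ is not contained in $N$. As there are no hits, neither of its end directions points along $N$. Apply Lemma~\ref{clear}.
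\end{proof}

\begin{lemma}\label{adjust}
Let $N$ be an embedded stationary real net whose vertices have degree at least three. Each of the following can be achieved by tilting, so that the resulting net is stationary.
\begin{itemize}
\item[(i)] The weights are replaced by any sufficiently close ones.
\item[(ii)] No two directions at a vertex are opposite.
\item[(iii)] A given ear is added with a small positive weight, the other weights changing slightly.
\end{itemize}
\end{lemma}

\begin{proof}
If unit vectors $u_i$ are not all parallel, the map $(u_i)\mapsto\sum w_iu_i$ on the product of spheres is a submersion there, because the image of its differential is $\sum u_i^\perp$. Three distinct unit vectors are never all parallel. So any small imbalance at a vertex can be corrected by tilting. This proves (i).

For (ii), suppose $u_1=-u_2$ at some vertex. If the other directions are not all parallel, tilt $u_1$ and use them to restore the balance. Otherwise, balance forces the vertex to have degree four, with $u_3=-u_4$, $w_1=w_2$ and $w_3=w_4$. In this case we twist the crossing as in~\cite{Talipov}. Take a unit vector $\nu$ orthogonal to $u_1$ and $u_3$. Tilt $u_1,u_2$ towards $\nu$ by a small angle $\alpha$, and $u_3,u_4$ towards $-\nu$ by the angle $\beta$ with $w_1\sin\alpha=w_3\sin\beta$. In both cases the number of opposite pairs drops, and we repeat.

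For (iii), give the ear weight $\varepsilon$. Suppose that one of its ends, with direction $v$, lies inside an edge of weight $w$. It divides the edge into two parts, with directions $u_1$ and $u_2$. Number them so that the first part reaches an old vertex without passing through the other end of the ear. Keep the weight and direction of the second part, and give the first part the weight $w'$ and direction $u_1'$ defined by
\[
w'u_1'=-wu_2-\varepsilon v .
\]
Now the new vertices are balanced. The imbalance at each old vertex is $O(\varepsilon)$, and we correct it as before.
\end{proof}

Given an embedded stationary real net, subdivide its edges into short segments, and confine each subdivision point to a small hypersurface orthogonal to its edge. The weighted length becomes a smooth function $F_g$ of the vertices and subdivision points. Its critical points near the given net are stationary nets. We call the net \textit{nondegenerate} if the Hessian of $F_g$ is invertible. For a single segment with fixed endpoints, the same condition says that the segment is nonconjugate. The next argument is standard; compare~\cite{IMN}.

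\begin{lemma}\label{nondeg}
An ear of a geodesic graph $N$ can be made nonconjugate by a perturbation off $N$. An embedded stationary real net whose vertices have degree at least three can be made nondegenerate by a perturbation off its vertices. In both cases the curves do not change.
\end{lemma}

\begin{proof}
Consider the second statement. Let $f\ge0$ be the squared distance to the net, multiplied by a cutoff concentrated near one interior point of each edge. The net is stationary for $g_t=e^{2tf}g$. Let $H_t$ be the Hessian of $F_{g_t}$. A variation $\xi$ of the vertices and subdivision points determines a broken Jacobi field $J$, and
\[
\dot H_0(\xi,\xi)=\sum_ew_e\int_e\operatorname{Hess}f(J,J)\ge0 .
\]
If $\xi\in\ker H_0$, then $J^\perp$ is an unbroken Jacobi field on each edge. If also $\dot H_0(\xi,\xi)=0$, then $J^\perp$ vanishes on an arc of each edge, hence everywhere. Each vertex has two nonparallel directions, so $\xi=0$. Thus $\dot H_0$ is positive definite on $\ker H_0$, and $H_t$ is invertible for small $t>0$. The first statement follows in the same way, with the endpoints fixed.
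\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-a}]
We start from any metric and reach an interior point of $\mathcal M_{\Gamma,U}$ by finitely many arbitrarily small changes. Put $k=2n-1$. Let $C\subset\Gamma$ be a cycle with disjoint chords $P_1,\dots,P_k$. List the distinct endpoints of these chords in cyclic order as $a_1,\dots,a_m$.

\medskip\noindent\textbf{Step 1. A segment with chords.}
By a \textit{rod} we mean a short segment in $U$ with distinct points $z_1,\dots,z_m$ marked on it in order, $z_1$ and $z_m$ being its ends. Choose a rod. Let $\mathcal J$ be the space of Jacobi fields along it with constant tangential component. Then $\dim\mathcal J=k$, and no nonzero element of $\mathcal J$ vanishes at two points. We regard $\mathcal J$ as a subspace of $T_zM^m$, where $z=(z_1,\dots,z_m)$.

For $j=1,\dots,k$ in turn, use Lemma~\ref{ear} to attach an ear $\gamma_j^+$ between the marked points that correspond to the ends of $P_j$. Tilt it so that its directions $u,u'$ are not parallel to any direction already present at those points. Then the graph still contains no closed geodesic. The ear defines a functional
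\[
\lambda_j(J)=-\langle u,J\rangle-\langle u',J\rangle
\]
on $\mathcal J$. Some nonzero $J$ is annihilated by $\lambda_1,\dots,\lambda_{j-1}$, and it is nonzero at one of the two ends. A further tilt therefore gives $\lambda_j(J)\neq0$. Finally, make the ear nonconjugate by Lemma~\ref{nondeg}, and denote its length function by $L_j^+$.

The functionals $\lambda_j=dL_j^+|_{\mathcal J}$ now form a basis of $\mathcal J^*$. All these properties, including embeddedness, persist when the metric and the rod are changed slightly.

\medskip\noindent\textbf{Step 2. The linearized balance equation.}
Write $d_i=d(z_i,z_{i+1})$. We view $d_i$ and $L_j^+$ as functions on $M^m$ near $z$. Let $H$ be the Hessian of $\sum d_i$ at $z$. It is the index form of the rod, evaluated on broken normal Jacobi fields.

Consider triples $\zeta=(\xi,w,c)$, where $w\in\R^{m-1}$, $c\in\R^k$, and $\xi\in T_zM^m$ is normal to the rod with $\xi_1=\xi_m=0$. They form a space of dimension
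\[
(m-2)(n-1)+(m-1)+(2n-1)=mn .
\]
We claim that the linear map
\[
A\zeta=H\xi+\sum_iw_i\nabla d_i+\sum_jc_j\nabla L_j^+\in T_zM^m
\]
is invertible. Suppose $A\zeta=0$. For $J\in\mathcal J$ we have $\langle\nabla d_i,J\rangle=0$. We also have $\langle H\xi,J\rangle=0$, because $J$ is an unbroken Jacobi field and $\xi$ vanishes at the ends. Hence $\sum c_j\lambda_j=0$, so $c=0$. Pairing with $\xi$ now gives $\langle H\xi,\xi\rangle=0$, so $\xi=0$ because the rod is short. The vectors $\nabla d_i$ are independent, so $w=0$.

\medskip\noindent\textbf{Step 3. Reversing the chords.}
Fix $\eta>0$ with $k\eta\|A^{-1}\|<1/4$, and much smaller than the angles between the distinct tangent lines of the graph at each $z_i$.

For $j=1,\dots,k$ in turn, do the following. Any two marked points of a rod can be moved freely, so by Proposition~\ref{recurrence} we can move the rod slightly to make the ends of $\gamma_j^+$ a recurrent pair. Choose a nonconjugate segment $\gamma_j^-$ with the same ends such that
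\begin{equation}\label{opposite}
|\nabla L_j^++\nabla L_j^-|<\eta .
\end{equation}
By the choice of $\eta$, its end directions do not point along the graph built so far. Lemmas~\ref{clear} and~\ref{nondeg} replace it by a nonconjugate ear with the same end directions. The earlier conditions, including the bound on $\|A^{-1}\|$, are open and can be preserved.

Next, change the metric slightly so that it has only countably many closed geodesics. This is possible by the bumpy metric theorem~\cite{Anosov}. Move the rod once more so that $(z_1,z_m)$ is recurrent and $z_1$ lies on no closed geodesic.

\medskip\noindent\textbf{Step 4. Closing the cycle.}
Put $c_j^\pm=\max(\pm c_j,0)$. For small $\zeta=(\xi,w,c)$ define
\[
\Xi(\zeta)=\sum_i(1+w_i)\nabla d_i+\sum_j\bigl(c_j^+\nabla L_j^++c_j^-\nabla L_j^-\bigr),
\]
where the gradients are evaluated at $\exp_z\xi$ and carried to $T_zM^m$ by parallel transport. The map $\Xi$ is continuous. By~\eqref{opposite},
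\[
\Xi(\zeta)=\Xi(0)+A\bigl(\zeta+\rho(\zeta)\bigr),\qquad|\rho(\zeta)|\le|\zeta|/2,
\]
for small $\zeta$. For small $\theta$, the map $\zeta\mapsto\theta-\rho(\zeta)$ preserves the ball $|\zeta|\le2|\theta|$. By Brouwer's theorem, the equation $\Xi(\zeta)=\Xi(0)+A\theta$ has a solution in this ball.

The vector $\Xi(0)$ is the gradient of $d(z_1,z_m)$. Since this pair is recurrent, there is a geodesic $\sigma$ from $z_1$ to $z_m$ with $-\nabla L_\sigma$ as close to $\Xi(0)$ as we like. We can therefore solve
\[
\Xi(\zeta)+\nabla L_\sigma=0
\]
with $\zeta$ as small as we like. The endpoints of $\sigma$ do not move, so no estimate on the length or the Jacobi fields of $\sigma$ is needed.

This equation says that the following edges form a stationary real net:
\begin{itemize}
\item the short segments joining consecutive points $\exp_{z_i}\xi_i$, with weights $1+w_i$;
\item for each $j$ with $c_j\ne0$, the chord $\gamma_j^+$ or $\gamma_j^-$ selected by the sign of $c_j$, with weight $|c_j|$;
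\item the segment $\sigma$, with weight $1$.
\end{itemize}
Here $c\neq0$, since otherwise the net would be a closed geodesic through $z_1$. The edges other than $\sigma$ form a geodesic graph. The end directions of $\sigma$ are nearly opposite to those of the rod, so they do not point along this graph. Lemma~\ref{clear} makes $\sigma$ an ear without affecting stationarity.

Erase the vertices of degree two. We obtain an embedded stationary real net, with vertices in $U$, that is homeomorphic to
\[
\Gamma'=C\cup\bigcup_{c_j\ne0}P_j .
\]

\medskip\noindent\textbf{Step 5. The remaining edges.}
Suppose $\Gamma'\ne\Gamma$. As $\Gamma$ has no loops or cut vertices, some path in $\Gamma$ meets $\Gamma'$ exactly in its two distinct endpoints. Every edge of the net starts in $U$, so we may choose the homeomorphism to send these endpoints into $U$. By Lemma~\ref{adjust}(ii) we may assume that the net contains no closed geodesic. Lemma~\ref{ear} provides an ear between the two points, and Lemma~\ref{adjust}(iii) adds it to the net. Add the path to $\Gamma'$ and repeat until $\Gamma'=\Gamma$.

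Use Lemma~\ref{adjust} to remove opposite directions and to make the weights rational, and clear denominators. Then make the net nondegenerate by Lemma~\ref{nondeg}. A nondegenerate critical point of $F_g$ persists for all nearby metrics. The resulting nets are $C^1$-close to ours. So they are embedded, their vertices lie in $U$, and they have no opposite directions. Thus we have reached an interior point of $\mathcal M_{\Gamma,U}$.
\end{proof}

\begin{lemma}\label{graphs}
For each $k\ge1$, all but finitely many blocks contain a cycle with $k$ disjoint chords.
\end{lemma}

\begin{proof}
Let $\Gamma$ be a block without such a cycle, and let $C$ be any cycle in it. The closure of each component of the space $\Gamma\setminus C$ meets $C$ in at least two points, so it contains a chord. Hence there are fewer than $k$ components.

Let $B$ be a component that is not a single edge, and call its edges that end on $C$ \textit{legs}. Join their inner ends by a minimal tree in $B$. Together with the legs this gives a tree whose leaves are the outer ends of the legs, regarded as distinct. Put $q=(k+1)^2+1$. If there are sufficiently many legs in terms of $q$, this tree contains either a vertex of degree at least $q$ or a path through $q$ vertices of degree at least three. In both cases there is a path $P\subset B$, possibly a single vertex, joined to $C$ by $q$ paths whose interiors are disjoint from each other and from $P\cup C$.

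Order these paths along $P$, and cut $C$ open inside an edge. By the Erd\H{o}s--Szekeres theorem, $k+2$ of them have weakly monotone endpoints along $C$. The first and last of these, together with the intervening parts of $P$ and $C$, form a cycle. The other $k$ are disjoint chords of it, which is a contradiction.

So $\sum_{v\in C}(\deg v-2)$ is bounded in terms of $k$. This bounds the length of $C$ and the degrees of its vertices. Any two vertices of a block lie on a common cycle, so $\Gamma$ has bounded degree and bounded diameter.
\end{proof}

\begin{proof}[Proof of Main Theorem (a)]
Intersect the sets $\mathcal M_{\Gamma,U}$ over the countably many blocks $\Gamma$ covered by Proposition~\ref{prop-a}, and over $U$ in a countable basis of $M$. The intersection is residual. An embedded net with no opposite directions contains no closed geodesic. The last assertion is Lemma~\ref{graphs}.
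\end{proof}

\section{Proof of Main Theorem: arbitrary metrics}\label{sec-4}

Now $n\ge2$ and the metric is fixed. We borrow the language of stresses from the theory of tensegrities~\cite{RW}.

\begin{definition}
A \textit{frame} is a map of a finite multigraph into $M$ that takes each edge to a nonconjugate segment. Distinct vertices may have the same image. Let $V$ be the vertex set, and let $z\in M^V$ record the positions of the vertices. A \textit{stress} is a family of real numbers $w_e$, of any sign, such that $z$ is a critical point of $F_w=\sum w_eL_e$. It is \textit{nondegenerate modulo isometries} if the kernel of the Hessian of $F_w$ consists only of restrictions of Killing fields.
\end{definition}

Restrictions of Killing fields always lie in this kernel. The stresses form a vector space, on which nondegeneracy modulo isometries is the nonvanishing of a polynomial.

To any weights we associate the signed measure
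\[
\mu_w=\sum_ew_e\sum_{u}(\delta_u-\delta_{-u})
\]
on $SM$, where $u$ runs over the two end directions of $e$. It is unchanged by subdivision and vanishes for closed geodesics.

\begin{proposition}\label{prop-b}
For every nonempty open $U\subset M$ there is a frame with at most $460n^4$ edges such that:
\begin{itemize}
\item[(i)] the ends of each edge form a recurrent pair;
\item[(ii)] some stress is nondegenerate modulo isometries;
\item[(iii)] some stress $w$ has $\mu_w\ne0$ above $U$.
\end{itemize}
\end{proposition}

The idea is to find a bounded number of angles whose infinitesimal preservation forces a motion to be isometric. We then construct a stress whose Hessian detects any change in these angles.

Call $(p,a)$ \textit{regular} if $a\ne p$ and $a$ is not in the cut locus of $p$, and \textit{short} if $0<d(p,a)<r$. For a regular pair, let $v_{pa}\in T_pM$ be the direction of the minimizing geodesic to $a$. Let $Dv_{pa}(Y,X)$ be its covariant derivative when $p$ and $a$ move with velocities $Y$ and $X$. This is the initial derivative of the normal Jacobi field with end values $Y^\perp$ and $X^\perp$.

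\begin{definition}
A \textit{system} is a finite set $\E$ of regular ordered pairs. Their first entries are called \textit{stations} and their second entries \textit{anchors}. We require each station $p$ to be \textit{surrounded}: there are $n+1$ short pairs $(p,a)\in\E$ whose vectors $v_{pa}$ positively span $T_pM$.

A \textit{motion} of $\E$ assigns a vector $X_a\in T_aM$ to each anchor, and a \textit{state} $(Y_p,\Lambda_p)\in T_pM\times\operatorname{End}(T_pM)$ to each station, so that
\begin{equation}\label{motion}
Dv_{pa}(Y_p,X_a)=\Lambda_pv_{pa}\qquad\text{for all }(p,a)\in\E .
\end{equation}
\end{definition}

A Killing field $X$ gives the motion $X_a=X(a)$, $Y_p=X(p)$, $\Lambda_p=\nabla X(p)$. We need two observations about general motions.
\begin{itemize}
\item[(A)] If $(p,a),(p',a)\in\E$ and $v_{ap}\ne\pm v_{ap'}$, then the states at $p$ and $p'$ determine $X_a$. Indeed, by~\eqref{motion} they determine its projections to $v_{ap}^\perp$ and $v_{ap'}^\perp$.
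\item[(B)] The vectors at the anchors surrounding $p$ determine the state at $p$. To see this, suppose they vanish, and take a relation $\sum c_av_{pa}=0$ among the surrounding directions with all $c_a>0$. Then~\eqref{motion} gives $\sum c_a\operatorname{Hess}_pd(\cdot,a)\,Y_p=0$. This operator is positive definite, so $Y_p=0$, and then $\Lambda_p=0$.
\end{itemize}

\begin{lemma}\label{system}
Any $2n+2$ points of $M$ are among the anchors of a system with at most $183n^3$ pairs, all of whose motions come from Killing fields.
\end{lemma}

\begin{proof}
Fix $p_1\in M$ and a regular value $p_2\ne p_1$ of $\exp_{p_1}$. Only countably many complete geodesics pass through both points. Let $O$ be the complement of these geodesics and of the two cut loci. It is dense, and $v_{ap_1}\ne\pm v_{ap_2}$ for $a\in O$. Call a system \textit{determinate} if $p_1$ and $p_2$ are stations and each motion is determined by its states at these two points. A union of determinate systems is determinate. The space of motions of a determinate system has dimension at most $2(n+n^2)\le3n^2$.

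For each $x\in M$ we build a determinate system $\E_x$ in which $x$ is both a station and an anchor. Choose $x',x''$ near $x$ with $v_{xx'}\ne\pm v_{xx''}$. Surround each of $p_1,p_2,x,x',x''$ by $n+1$ points of $O$. For each such point $a$, add the pairs $(p_1,a)$ and $(p_2,a)$. Finally add $(x',x)$ and $(x'',x)$. Applying (A), then (B), then (A) shows that $\E_x$ is determinate. It has at most $15n+17\le24n$ pairs. For a short pair $(p,a)$ put
\[
\E_{pa}=\E_p\cup\E_a\cup\{(p,a)\}.
\]

Start with the union $\E$ of the systems $\E_x$ over the given points. If some motion of $\E$ fails to extend to some $\E\cup\E_{pa}$, replace $\E$ by that union. Restriction of motions is injective, so each replacement lowers the dimension of the space of motions. The process therefore stops, with
\[
|\E|\le(2n+2)\,24n+3n^2\cdot49n\le183n^3 .
\]

Take a motion of the final system. Its states at $p_1,p_2$ extend uniquely to a motion of each $\E_x$. Let $X(x),Y(x),\Lambda(x)$ be the values of this extension at $x$. By uniqueness, these fields agree with the given motion of $\E$, and they satisfy~\eqref{motion} for every short pair in $M$. Applying (A) with two fixed nearby stations shows that $X$ is smooth.

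Along a short geodesic leaving $p$ in direction $v$, equation~\eqref{motion} says that $X^\perp$ is the Jacobi field with initial data $(Y(p)^\perp,\Lambda(p)v)$. As $v$ is arbitrary, we get $Y=X$ and
\[
(\nabla_vX)^\perp=\Lambda v\qquad\text{for every unit vector }v .
\]
So $\Lambda$ is skew, and every nonzero vector is an eigenvector of $\nabla X-\Lambda$. Therefore $\nabla X=\Lambda+\varphi\,\mathrm{Id}$ with $\varphi=\frac1n\operatorname{div}X$, that is, $\mathcal L_Xg=2\varphi g$. The formula for the conformal variation of the connection gives
\[
\nabla^2_{v,v}X+R(X,v)v=(\mathcal L_X\nabla)(v,v)=2\,d\varphi(v)\,v-\nabla\varphi .
\]
The left side is parallel to $v$, because $X^\perp$ is a Jacobi field. Hence $\nabla\varphi$ is parallel to every $v$, and $\varphi$ is constant. Since $\int_M\operatorname{div}X=0$, we have $\varphi=0$. Thus $X$ is Killing and $\Lambda=\nabla X$.
\end{proof}

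\begin{proof}[Proof of Proposition~\ref{prop-b}]
Choose a set $Z\subset U$ of $2n+2$ points at mutual distances less than $r$, such that the directions from each of them to the others are pairwise nonparallel. Let $\E$ be given by Lemma~\ref{system}.

When the points of $\E$ are moved slightly, it remains a system, and the dimension of its space of motions cannot increase. Killing fields still inject into that space, so the conclusion of the lemma persists. By Proposition~\ref{recurrence}, we may thus assume that any two distinct points of $\E$ form a recurrent pair.

For a station $p$, let $W_p$ be the space of relations $\sum_ac_av_{pa}=0$, where $a$ runs over the anchors paired with $p$. For $c\in W_p$, let $Q_c(Y,X)$ be the Riemannian Hessian of $\sum c_ad(p,a)$. We regard it as a quadratic form in $Y\in T_pM$ and $X=(X_a)$. Call $c$ \textit{convex} if $Q_c(\cdot,0)$ is positive definite.

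A positive relation $c^*$ among the surrounding directions is convex. For each other anchor $a$ paired with $p$, add to $c^*$ a small nonzero multiple of a relation expressing $v_{pa}$ in terms of the surrounding directions. Together with $c^*$, these form a basis $c^1,\dots,c^s$ of $W_p$. Its elements are convex, and each has at most $n+2$ nonzero entries. Put $c^0=c^1+\dots+c^s$.

The vertices of our frame are the anchors, together with copies $p^0,\dots,p^s$ of each station $p$, all placed at $p$. Whenever $c^j_a\ne0$, join $p^j$ to $a$ by the minimizing geodesic. Give this edge weight $c^0_a$ if $j=0$, and weight $-c^j_a$ if $j\ge1$. Each copy is balanced and the forces on each anchor cancel, so these weights form a stress. Its Hessian is
\[
\sum_p\Bigl(Q_{c^0}(Y_p^0,X)-\sum_{j\ge1}Q_{c^j}(Y_p^j,X)\Bigr)
=\sum_p\sum_{j\ge1}\Bigl(Q_{c^j}(Y_p^0,X)-Q_{c^j}(Y_p^j,X)\Bigr).
\]

Consider a vector in the kernel of this form. Varying $Y_p^j$ alone shows that $Y_p^j$ is the unique minimizer of $Q_{c^j}(\cdot,X)$. So every term on the right is nonnegative. Their sum is zero, so $Y_p^j=Y_p^0$ for all $j$. The equations for the minimizers now give
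\[
\sum_ac_a\,Dv_{pa}(Y_p^0,X_a)=0\qquad\text{for all }c\in W_p .
\]
Hence $v_{pa}\mapsto Dv_{pa}(Y^0_p,X_a)$ extends to a linear map $\Lambda_p$. We have obtained a motion of $\E$, and it comes from a Killing field. This proves (ii).

Finally, add the short edges between all pairs of anchors in $Z$, and extend the stress above by zero. There are $(n+1)(2n+1)$ new edges, and only $n(2n+2)$ balance equations at $Z$. So the new edges carry a nonzero stress, and this stress satisfies (iii) by the choice of $Z$. The total number of edges is at most
\[
(n+3)|\E|+(n+1)(2n+1)\le460n^4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Main Theorem (b)]
Take the frame of Proposition~\ref{prop-b}. We make its weights positive, then rational, and then remove closed geodesics.

Let $e$ be an edge with ends $x,y$. Since $(x,y)$ is recurrent, the convex cone generated by $D(x,y)$ is dense in the linear span of $D(x,y)$. Being convex, it equals that span. By Carath\'eodory's theorem, $-\nabla L_e$ is a positive combination of at most $2n$ elements of $D(x,y)$. Add the corresponding segments as new edges between the same two vertices. Doing this for every $e$ gives a frame with at most $1150n^5$ edges that carries a strictly positive stress.

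By (iii), there is a continuous function $\psi$ on $SM$, supported above $U$, such that the functional $w\mapsto\int\psi\,d\mu_w$ is not identically zero on stresses. The positive stresses form a nonempty open subset of the space of stresses. By (ii), we can therefore choose a positive stress $w$ that is nondegenerate modulo isometries and satisfies $\int\psi\,d\mu_w\ne0$.

Use normal coordinates $\xi\in T_zM^V$. Let $\Pi$ be the orthogonal projection onto the restrictions of Killing fields. The function $F_w+\frac12|\Pi\xi|^2$ has a nondegenerate critical point at $0$. So for positive rational weights $w'$ close to $w$, the function $F_{w'}+\frac12|\Pi\xi|^2$ has a critical point $\xi$ close to $0$. Choose a Killing field whose restriction at $z$ is $\Pi\xi$, depending linearly on $\Pi\xi$. Its flow preserves $F_{w'}$, so differentiating along it gives
\[
0=|\Pi\xi|^2\bigl(1+O(|\xi|)\bigr).
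\]
Thus $\Pi\xi=0$, and $\xi$ is a critical point of $F_{w'}$. Clearing denominators gives a stationary geodesic net. By continuity, its measure $\mu$ satisfies $\int\psi\,d\mu\ne0$.

Regard each complete geodesic carrying an edge as an immersed line, or as an immersed circle traversed once. The ends of the edges cut these lines and circles into at most $2300n^5\le(5n)^5$ bounded intervals. Give each interval the total weight of the edges running over it, counted with repetition. On each circle, subtract the smallest of these weights from all of them. Keep the intervals of positive weight as edges, and identify ends that lie at the same point of $M$.

These operations do not change $\mu$. The weighted sum of the directions at a point $x$ is $\frac12\int_{S_xM}u\,d\mu(u)$, so the new net is stationary. It has a vertex in $U$, because $\mu\ne0$ above $U$. Every closed geodesic now has an arc along which no edge runs. Such an arc meets the net in only finitely many points, so the net contains no closed geodesic.
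\end{proof}

\end{document}
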